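\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{fed}{\textbf{Definition}}[section]
\newtheorem{thm}[fed]{\textbf{Theorem}}
\newtheorem{lemma}[fed]{\textbf{Lemma}}
\newtheorem{cor}[fed]{\textbf{Corollary}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\lk}{\mathrm{lk}}
\newcommand{\slk}{\mathrm{sl}}
\newcommand{\gen}{\mathrm{gen}}

\begin{document}
\title{A Hamiltonian version of the theorem of Lusternik and Schnirelmann}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The theorem of the three simple closed geodesics is extended to all fiberwise starshaped hypersurfaces in $T^*S^2$ which are invariant under time reversal, simplicity being expressed by linking numbers. No convexity or nondegeneracy is assumed. For Riemannian and reversible Finsler $2$-spheres this gives a proof without curve shortening, and three simple closed geodesics which meet pairwise in exactly two points.
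\end{abstract}

\section{Introduction}

In \cite{ls} Lusternik and Schnirelmann announced that every Riemannian metric on $S^2$ has three simple closed geodesics. The difficult point is to shorten curves without creating self-intersections, and complete proofs came much later, see \cite{ballmann, grayson}. The theorem was extended to reversible Finsler metrics by De Philippis, Marini, Mazzucchelli and Suhr \cite{dmms}, using a parabolic flow due to Angenent and Oaks. They also extended a complement which was stated by Lusternik and proved by Mazzucchelli and Suhr \cite{mazzucchelli-suhr}: if all simple closed geodesics have the same length, then every geodesic is simple closed.

Are these theorems about curves on a surface, or about Hamiltonian flows? Frauenfelder, Lange and Suhr \cite{fls} raised this question for the theorem of Gromoll and Grove \cite{gromoll-grove}, whose original proof rests on the three geodesics. They showed that the common minimal period found by Gromoll and Grove persists for periodic Hamiltonian structures on $\R P^3$ with a fixed point free time reversal. On the other hand, they argued that simplicity, and with it the theorem of Lusternik and Schnirelmann, has no Hamiltonian counterpart, since symplectic transformations destroy the projection to $S^2$.

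In this note we show that such a counterpart exists. The time reversal associates to a closed orbit $\gamma$ in $S^*S^2\cong\R P^3$ a second orbit $\bar\gamma$. For a geodesic flow the number of double points of the underlying geodesic is
$$\tfrac12\big(\slk(\gamma)+\lk(\gamma,\bar\gamma)\big),$$
where the self-linking number $\slk$ and the linking number $\lk$ are computed in the double cover $S^3$. The geodesic is simple precisely if $\slk(\gamma)=-1$ and $\lk(\gamma,\bar\gamma)=1$. These two equations involve only the contact structure and the time reversal, and we take them as the definition of a \emph{simple} orbit. Our main result, Theorem~\ref{main}, implies the following for every fiberwise starshaped hypersurface in $T^*S^2$ which is invariant under $(q,p)\mapsto(q,-p)$.
\begin{description}
\item[(i)] There are three distinct pairs $\{\gamma_i,\bar\gamma_i\}$ of simple closed orbits, and any two of these six orbits have linking number one.
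\item[(ii)] If all simple closed orbits have the same period, then every trajectory is a simple closed orbit.
\end{description}
As a consequence the full statement of Gromoll and Grove, simplicity included, holds for these flows. For geodesic flows the linking assertion in (i) says that the three geodesics meet pairwise in exactly two points, as the principal ellipses of an ellipsoid do. We have not found this in the literature even for Riemannian metrics.

The number three is optimal, as a triaxial ellipsoid close to a round sphere shows. The symmetry cannot be dropped, since Katok's Finsler metrics \cite{katok} have only two closed orbits. Nor can it be replaced by a reversing involution with fixed points. Indeed, the quotient of an irrational ellipsoid in $\C^2$ by $\pm1$ is invariant under complex conjugation and has only two closed orbits.

Let us compare (i) with what is known about Reeb flows. Hofer, Wysocki and Zehnder \cite{hwz-unknot} found one unknotted orbit of self-linking number $-1$ for every Reeb flow on the tight three-sphere, see \cite{cioba-wendl} for other manifolds. Under the assumption of dynamical convexity there are two orbits forming a Hopf link, by \cite{hwz-convex} on $S^3$ and by Hryniewicz and Salom\~ao \cite{hryniewicz-salomao} on $\R P^3$. Hryniewicz, Salom\~ao and Siefring \cite{hss} conjecture that on the tight three-sphere this assumption is superfluous. The dichotomy of two or infinitely many orbits \cite{cghhl} needs no convexity, but does not prescribe linking numbers. For the flows considered here we obtain, without any assumption on indices, six orbits whose lifts form a link concordant to six Hopf fibers. We do not prove that this link is isotopic to six Hopf fibers. In contrast to \cite{fls} we also need the flow to be a Reeb flow.

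In the proof the curve shortening flow is replaced by Gromov's pseudoholomorphic lines \cite{gromov} through a point of $\C P^2$. After stretching the neck along the lifted hypersurface, each line becomes a long path of loops along which the action is monotone. The lines form a two-sphere on which the time reversal acts as the antipodal map, and a minimax argument on this sphere produces closed orbits. They are simple, and in particular not multiply covered, because a line is embedded and meets its mirror image exactly once.

Several ingredients are borrowed. Stretching lines along a starshaped hypersurface and the almost complex structures we use go back to Hofer, Wysocki and Zehnder \cite{hwz-convex, hwz-foliations}, and the bubbling argument is Hofer's \cite{hofer}. Lusternik--Schnirelmann theory on spaces of holomorphic curves was introduced by Floer \cite{floer} and Hofer \cite{hofer-ls}. The formula for the number of double points comes from Birkhoff's annulus \cite{birkhoff} and is a relative of the relation between Arnold's invariants $J^+$ and $J^-$, see \cite{arnold}.

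\section{Real contact forms and simple orbits}

Let $\Sigma=S^*S^2$ be the unit cotangent bundle of the round sphere, $\lambda_0$ its Liouville form and $\xi=\ker\lambda_0$. We orient $\Sigma$ by $\lambda_0\wedge d\lambda_0$. The involution $\rho(q,p)=(q,-p)$ has no fixed points, satisfies $\rho^*\lambda_0=-\lambda_0$, and preserves $\xi$ and the orientation.

\begin{fed}
A \emph{real contact form} on $\Sigma$ is a one-form $\lambda=f\lambda_0$, where $f\colon\Sigma\to(0,\infty)$ is smooth and $f\circ\rho=f$.
\end{fed}
By radial projection, real contact forms correspond to the fiberwise starshaped hypersurfaces in $T^*S^2$ which are invariant under time reversal. The triple $(\Sigma,d\lambda,\rho)$ is a real Hamiltonian manifold in the sense of \cite{fls}.

By an \emph{orbit} of $\lambda$ we mean a closed trajectory of its Reeb vector field, regarded as an embedded circle $\gamma$ oriented by the flow. Its \emph{period} is the minimal period $\int_\gamma\lambda$. The circle $\rho(\gamma)$ is again an orbit, denoted by $\bar\gamma$. Since $\rho$ reverses the Reeb vector field, we have $\bar\gamma=-\rho_*\gamma$ as cycles. An orientation reversing diffeomorphism of a circle has a fixed point, so that, as observed in \cite{fls},
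\begin{equation}\label{free}
\bar\gamma\neq\gamma.
\end{equation}

We write the points of $S^3\subset\C^2$ as unit quaternions $y=z_1+z_2j$ and let $\alpha_0=\langle iy,dy\rangle$. The Reeb flow of $\alpha_0$ is the Hopf flow $y\mapsto e^{it}y$. Left multiplication by $j$ is the antilinear map
$$j(z_1,z_2)=(-\bar z_2,\bar z_1),\qquad j^2=-\mathrm{id},\qquad j^*\alpha_0=-\alpha_0.$$
Regard $S^2$ as the set of imaginary unit quaternions and identify its tangent and cotangent vectors. Then
$$\Pi\colon S^3\to\Sigma,\qquad \Pi(y)=(\bar yjy,-\bar yky)$$
is a double covering with deck transformation $-\mathrm{id}$, and $\Pi\circ j=\rho\circ\Pi$. Evaluating on the vectors $iy,jy,ky$ one finds $\Pi^*\lambda_0=2\alpha_0$. We denote $\ker\alpha_0$ by $\xi$ as well.

For disjoint one-cycles $K,L$ in $\Sigma$ let $\lk(K,L)\in\Z$ be the linking number of their full preimages in $S^3$. It has the following properties.
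\begin{description}
\item[(a)] If $K=\partial A$, then $\lk(K,L)=2\,A\cdot L$.
\item[(b)] $\lk(\rho_*K,\rho_*L)=\lk(K,L)$.
\item[(c)] $\lk(K,L)$ is odd if and only if both $K$ and $L$ are nonzero in $H_1(\Sigma)=\Z_2$.
\end{description}
For (c) note that by (a) and symmetry the parity depends only on the homology classes, and that two Hopf fibers link once. The \emph{self-linking number} of an orbit is $\slk(\gamma)=\lk(\gamma,\gamma')$, where $\gamma'$ is a small push-off of $\gamma$ along a nowhere vanishing section of $\xi$ over $\Sigma$. The generator of the rotation of the fibers is such a section, and any two are homotopic because $H^1(\Sigma;\Z)=0$.

\begin{fed}
An orbit $\gamma$ of a real contact form is called \emph{simple} if
$$\slk(\gamma)=-1\qquad\text{and}\qquad\lk(\gamma,\bar\gamma)=1.$$
\end{fed}
Simple orbits are noncontractible by (c). The notion is invariant under all contactomorphisms commuting with $\rho$, whether or not they preserve the fibers. The geodesic flow of a reversible Finsler metric is the Reeb flow of a real contact form, and in this case the next lemma justifies the name.

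\begin{lemma}\label{finsler}
Suppose that $\lambda$ comes from a reversible Finsler metric on $S^2$. Let $\gamma$ and $\delta\neq\gamma,\bar\gamma$ be orbits, and let $b$ and $d$ be the underlying prime closed geodesics. Then
\begin{description}
\item[(i)] $\lk(\gamma,\delta)+\lk(\gamma,\bar\delta)=\#\{(t,t'):b(t)=d(t')\}$,
\item[(ii)] $\slk(\gamma)+\lk(\gamma,\bar\gamma)=\#\{(t,t'):t\neq t',\ b(t)=b(t')\}$,
\item[(iii)] $\gamma$ is simple if and only if $b$ is embedded.
\end{description}
\end{lemma}
\textbf{Proof: }By the Legendre transform we identify $\Sigma$ with the Finsler unit tangent bundle. Let $A\colon S^1\times[0,1]\to\Sigma$ be the immersed annulus for which $A(t,\cdot)$ runs counterclockwise through the fiber over $b(t)$ from $\dot b(t)$ to $-\dot b(t)$. At an interior point $A(t,r)$ the Reeb vector field projects to a vector transverse to $\dot b(t)$, and is therefore transverse to $A$. We orient $A$ by $d\lambda$, so that trajectories cross its interior positively. The boundary of $A$ is $\pm(\gamma+\bar\gamma)$, and by Stokes' theorem the sign is positive.

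If $b(t)=d(t')$, then $\dot d(t')\neq\pm\dot b(t)$, because $\delta\neq\gamma,\bar\gamma$. Hence exactly one of the vectors $\pm\dot d(t')$ lies on the arc $A(t,\cdot)$, and it lies in its interior. The right hand side of (i) is thus equal to $A\cdot(\delta+\bar\delta)$. By (a) and (b)
$$2\,A\cdot(\delta+\bar\delta)=\lk(\gamma+\bar\gamma,\delta+\bar\delta)=2\,\lk(\gamma,\delta)+2\,\lk(\gamma,\bar\delta).$$

To prove (ii), push $\partial A$ slightly off in a direction transverse to $A$ and call the result $L$. The direction of the fibers is tangent to $A$ and transverse to $\partial A$, so it defines a homotopic framing of $\partial A$. Since $\slk(\bar\gamma)=\slk(\gamma)$ by (b), we get
$$2\,A\cdot L=\lk(\gamma+\bar\gamma,L)=2\,\slk(\gamma)+2\,\lk(\gamma,\bar\gamma).$$
Locally $L$ misses the sheet of $A$ from which it was pushed off. If $t\neq t'$ and $b(t)=b(t')$, then $\dot b(t')\neq\dot b(t)$ because $b$ is prime, and $\dot b(t')\neq-\dot b(t)$ by (\ref{free}). As before each such ordered pair contributes $+1$ to $A\cdot L$, and there are no other intersections.

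By (ii), if $\gamma$ is simple then $b$ is embedded. For the converse consider pairs $(b,p)$ consisting of an embedded closed curve and a field of covectors along it with $p(\dot b)>0$. Each pair defines the two component link $t\mapsto(b(t),\pm p(t)/|p(t)|)$ in $\Sigma$. Every embedded circle in $S^2$ is isotopic to a great circle and the condition on $p$ is convex. Hence $\lk(\gamma,\bar\gamma)$ has the same value as for the round metric, which is one. Now (ii) gives $\slk(\gamma)=-1$. \hfill $\square$

\section{Holomorphic lines}

From now on we fix a real contact form $\lambda=f\lambda_0$. We regard $f$ as a $j$-invariant function on $S^3$ and abbreviate
$$\alpha=f\alpha_0=\tfrac12\Pi^*\lambda,\qquad m=\min f,\qquad M=\max f.$$
Choose a smooth nondecreasing function $\beta\colon\R\to[0,1]$ which vanishes on $(-\infty,0]$ and equals one on $[1,\infty)$. For $n\in\mathbb{N}$ and $(a,y)\in\R\times S^3$ put
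$$f_n(a,y)=m+\beta(a+2n^2+1)\big(f(y)-m\big)+\beta(a-2n^2)\big(M-f(y)\big).$$
Then $\partial_af_n\geq0$, and $f_n$ equals $m$ for $a\leq-2n^2-1$, equals $f$ for $|a|\leq2n^2$, and equals $M$ for $a\geq2n^2+1$. All derivatives of $f_n$ are bounded independently of $n$.

Let $\theta=f_n\alpha_0\in\Omega^1(\R\times S^3)$, and let $R$ be the vector field which on each slice $\{a\}\times S^3$ is the Reeb vector field of the restriction of $\theta$. Define an almost complex structure $J_n$ by
$$J_n\partial_a=R,\qquad J_n|_\xi=i.$$
It satisfies $\theta\circ J_n=da$. The maps $-\mathrm{id}$ and $j$ act on the second factor of $\R\times S^3$. The first one is holomorphic. The second one is antiholomorphic, because it sends $R$ to $-R$ and is antilinear on $\xi$. For $X=x_1\partial_a+x_2R+X^\xi$ with $X^\xi\in\xi$ we have
\begin{equation}\label{positive}
\begin{aligned}
(da\wedge\theta)(X,J_nX)&=x_1^2+x_2^2,\\
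d\theta(X,J_nX)&=(\partial_a\log f_n)(x_1^2+x_2^2)+2f_n|X^\xi|^2.
\end{aligned}
\end{equation}

Choose an increasing diffeomorphism $\tau$ of $\R$ with $\tau(a)=a/m$ for $a\leq-2n^2-1$ and $\tau(a)=a/M$ for $a\geq2n^2+1$. We identify $\R\times S^3$ with $\C^2\setminus\{0\}$ by $(a,y)\mapsto e^{\tau(a)}y$. Then $J_n=i$ near the origin and outside a compact subset of $\C^2$. Hence $J_n$ extends to $\C P^2=\C^2\cup L_\infty$, and is standard near $0$ and near the line at infinity $L_\infty$.

\begin{lemma}\label{tame}
The structure $J_n$ is tamed by a symplectic form on $\C P^2$ which is isotopic to a positive multiple of the Fubini--Study form.
\end{lemma}
\textbf{Proof: }Let $\phi=e^{2\tau}/(1+e^{2\tau})$. Up to normalization the Fubini--Study form is $\omega_0=d(\phi\alpha_0)$. The form $\omega=d(\phi\theta)$ equals $m\omega_0$ near $0$ and $M\omega_0$ near $L_\infty$, so it extends to $\C P^2$. Since $\phi>0$ and $\phi'>0$, it tames $J_n$ by (\ref{positive}), and in particular it is symplectic. The same computation, with $(1-r)f_n+rM$ in place of $f_n$, shows that $(1-r)\omega+rM\omega_0$ is symplectic for all $r\in[0,1]$. These forms have the same integral over $L_\infty$, so Moser's theorem applies. \hfill $\square$
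\\ \\
We use the following result from \cite[2.4.A]{gromov}, see also \cite[Section 7.4]{mcduff-salamon}. It requires no genericity, so the symmetries of $J_n$ do no harm.

\begin{thm}[Gromov]\label{gromov}
Let $J$ be an almost complex structure on $\C P^2$ tamed by the Fubini--Study form, and call the image of a $J$-holomorphic sphere of degree one a \emph{line}. Every such sphere is an embedding. Two distinct points lie on exactly one line. Two distinct lines meet in exactly one point, transversally and positively. Every sequence of $J$-holomorphic spheres of degree one has a subsequence which converges in $C^\infty$ after reparametrization by M\"obius transformations.
\end{thm}
By Lemma~\ref{tame} the conclusions hold for $J_n$, and $L_\infty$ is one of the lines.

\begin{lemma}\label{lines}
For every $v\in\C^2\setminus\{0\}$ there is a unique $J_n$-holomorphic sphere $w_v\colon\C\cup\{\infty\}\to\C P^2$ of degree one such that
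$$w_v(0)=0,\qquad\lim_{\zeta\to\infty}w_v(\zeta)/\zeta=v.$$
It maps $\C^*$ to $\C^2\setminus\{0\}$, depends continuously on $v$ in the $C^\infty$-topology, and satisfies for all $\kappa\in\C^*$
$$w_{\kappa v}(\zeta)=w_v(\kappa\zeta),\qquad w_{-v}(\zeta)=-w_v(\zeta),\qquad w_{jv}(\zeta)=jw_v(\bar\zeta).$$
\end{lemma}
\textbf{Proof: }Parametrize the line through $0$ and $[v]\in L_\infty$ by a sphere $w$ with $w(0)=0$ and $w(\infty)=[v]$. This determines $w$ up to $\zeta\mapsto\kappa\zeta$. The line is embedded and meets $L_\infty$ only in $[v]$, transversally, and $J_n$ is standard near $L_\infty$. Hence $w(\C^*)\subset\C^2\setminus\{0\}$, and $w$ has a simple pole at infinity whose leading coefficient is a nonzero multiple of $v$. This proves existence and uniqueness. The three identities follow from uniqueness.

Suppose that $v_k\to v$. After passing to a subsequence, $w_{v_k}\circ\psi_k$ converges to a sphere $w$ for suitable M\"obius transformations $\psi_k$, and the points $\psi_k^{-1}(0)$ and $\psi_k^{-1}(\infty)$ converge. Their limits are distinct, since $w$ maps them to $0$ and $[v]$. We may therefore assume that $\psi_k(\zeta)=\kappa_k\zeta$. Then $\kappa_kv_k$ converges to the leading coefficient of $w$, which is not zero. Hence $\kappa_k\to\kappa\in\C^*$ and $w=w_{\kappa v}$, so that $w_{v_k}\to w_v$. \hfill $\square$
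\\ \\
Let $S^1=\R/2\pi\Z$ and consider the cylinder $u=(a,y)\colon\R\times S^1\to\R\times S^3$ given by $u(s,t)=w_v(e^{s+it})$. The equation $\partial_tu=J_n\partial_su$ implies
\begin{equation}\label{cr}
\theta(\partial_su)=-\partial_ta,\qquad\theta(\partial_tu)=\partial_sa.
\end{equation}
Hence $u^*d\theta=\Delta a\,ds\wedge dt$, and (\ref{positive}) gives
\begin{equation}\label{laplace}
\Delta a=(\partial_a\log f_n)|\nabla a|^2+2f_n\big|(\partial_su)^\xi\big|^2\geq0.
\end{equation}
Near the two ends $a$ equals $m\log|w_v|$ and $M\log|w_v|$, respectively. Since $w_v$ has a simple zero and a simple pole, $\partial_sa$ tends uniformly to $m$ as $s\to-\infty$ and to $M$ as $s\to\infty$. By (\ref{laplace}) the mean height
$$\bar a(s)=\frac1{2\pi}\int_{S^1}a(s,t)\,dt$$
is convex, and therefore $m\leq\bar a'\leq M$. For $v\in S^3$ and $h\in\R$ there is thus a unique number $\sigma=\sigma(v,h)$ with $\bar a(\sigma)=h$, and it depends continuously on $(v,h)$. We define
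$$u^n_{v,h}(s,t)=w_v(e^{\sigma+s+it}),\qquad \A_n(v,h)=2\pi\bar a'(\sigma),$$
and denote the components of $u^n_{v,h}$ by $a^n_{v,h}$ and $y^n_{v,h}$. By (\ref{cr}), the \emph{action} $\A_n(v,h)$ is the integral of $\theta$ over the loop $u^n_{v,h}(0,\cdot)$. Lemma~\ref{lines} yields
\begin{equation}\label{symmetry}
\begin{aligned}
u^n_{e^{ir}v,h}(s,t)&=u^n_{v,h}(s,t+r),\\
u^n_{v,h}(s,t+\pi)&=-u^n_{v,h}(s,t),\\
u^n_{jv,h}(s,t)&=ju^n_{v,h}(s,-t),
\end{aligned}
\end{equation}
where the sign and $j$ act on $\C^2\setminus\{0\}$, that is, on the $S^3$-component.

\begin{lemma}\label{action}
The function $\A_n\colon S^3\times\R\to[2\pi m,2\pi M]$ is continuous, invariant under the Hopf flow and under $j$, and nondecreasing in $h$. Moreover, the following holds for $a=a^n_{v,h}$.
\begin{description}
\item[(i)] For every $r>0$
$$\int_{[-r/M,r/M]\times S^1}\Delta a\,ds\,dt\leq\A_n(v,h+r)-\A_n(v,h-r).$$
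\item[(ii)] For every smooth nondecreasing function $\chi\colon\R\to[0,1]$
$$\int_{\R\times S^1}\chi'(a)|\nabla a|^2\,ds\,dt\leq2\pi M.$$
\item[(iii)] For every $h$ the map $S^3\to S^3$, $v\mapsto y^n_{v,h}(0,0)$ is surjective.
\end{description}
\end{lemma}
\textbf{Proof: }The first sentence follows from the preceding discussion. The right hand side of (i) is the integral of $\Delta a\geq0$ between the circles of mean heights $h-r$ and $h+r$. Because $\bar a'\leq M$, this region contains $[-r/M,r/M]\times S^1$.

For (ii) integrate the inequality $\chi'(a)|\nabla a|^2\leq\mathrm{div}(\chi(a)\nabla a)$ over $[-S,S]\times S^1$. If $S$ is large, then $\partial_sa>0$ on both boundary circles, so the result is at most $\int\partial_sa(S,t)\,dt\leq2\pi M$.

Finally, by Lemma~\ref{lines} and compactness of $S^3$, the maps $v\mapsto y^n_{v,h}(s,0)$ converge uniformly to the identity as $s\to\infty$. Hence all of them have degree one, which proves (iii). \hfill $\square$

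\section{Stationary sequences}

In this section we fix heights $h_n\in[-n^2,n^2]$, and $n$ tends to infinity along a subsequence of the integers.

\begin{fed}
A sequence $v_n\in S^3$ is called \emph{stationary at level $c$} if both $\A_n(v_n,h_n-n)$ and $\A_n(v_n,h_n+n)$ converge to $c$.
\end{fed}
Necessarily $c\geq2\pi m>0$. For a stationary sequence we abbreviate
$$u_n=(a_n,y_n)=u^n_{v_n,h_n}.$$

\begin{lemma}\label{compact}
If $v_n$ is stationary at level $c$, then a subsequence of $(a_n-h_n,y_n)$ converges in $C^\infty_{\mathrm{loc}}(\R\times S^1)$ to
$$(s,t)\mapsto\Big(\frac{cs}{2\pi},x\Big(\frac{ct}{2\pi}\Big)\Big),$$
where $x\colon\R/c\Z\to S^3$ is a trajectory of the Reeb vector field of $\alpha$.
\end{lemma}
\textbf{Proof: }By Lemma~\ref{action}\,(i)
\begin{equation}\label{small}
\int_{[-n/M,n/M]\times S^1}\Delta a_n\,ds\,dt\longrightarrow0.
\end{equation}
We claim that $|du_n|$, measured in the product metric of $\R\times S^3$, is bounded on $[-n/2M,n/2M]\times S^1$ independently of $n$. Suppose not. By Hofer's lemma \cite[Section 4.6]{mcduff-salamon} we find, along a subsequence, points $z_n$ at distance at most one from these cylinders and numbers $\epsilon_n\to0$ such that $r_n=|du_n(z_n)|$ satisfies $\epsilon_nr_n\to\infty$, and $|du_n|\leq2r_n$ on the disc of radius $\epsilon_n$ about $z_n$. Put $b_n=a_n(z_n)$ and consider
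$$z\mapsto\big(a_n(z_n+z/r_n)-b_n,\;y_n(z_n+z/r_n)\big),\qquad|z|\leq\epsilon_nr_n.$$
A subsequence of the functions $f_n(\cdot+b_n,\cdot)$ converges in $C^\infty_{\mathrm{loc}}$ to a function $f_\infty\geq m$ with $\partial_af_\infty\geq0$. The corresponding translates of $J_n$ converge to the almost complex structure $J_\infty$ defined by $f_\infty$. By elliptic estimates a subsequence of the rescaled maps converges in $C^\infty_{\mathrm{loc}}$ to a $J_\infty$-holomorphic map $\hat u=(\hat a,\hat y)\colon\C\to\R\times S^3$ with
$$|d\hat u|\leq2,\qquad|d\hat u(0)|=1.$$
It satisfies (\ref{cr}) and (\ref{laplace}) with $f_\infty$ in place of $f_n$. By (\ref{small}) the function $\hat a$ is harmonic. As its gradient is bounded, it is affine. By (\ref{laplace}) the $\xi$-component of $d\hat u$ vanishes, so (\ref{cr}) and $d\hat u(0)\neq0$ show that $\hat a$ is not constant. If $\chi\colon\R\to[0,1]$ has positive derivative, we conclude that
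$$\int_\C\chi'(\hat a)|\nabla\hat a|^2=\infty.$$
On the other hand, Lemma~\ref{action}\,(ii) for the functions $\chi(\cdot-b_n)$ and Fatou's lemma bound this integral by $2\pi M$. This contradiction proves the claim.

The function $a_n(0,\cdot)-h_n$ has mean value zero, so by the claim $a_n-h_n$ is bounded on compact sets. Since $|h_n|\leq n^2$, every compact set is eventually mapped by $u_n$ into the region $|a|\leq2n^2$, where $\theta=\alpha$ and $J_n$ is translation invariant and independent of $n$. Hence a subsequence of $(a_n-h_n,y_n)$ converges in $C^\infty_{\mathrm{loc}}$ to a holomorphic cylinder $(a,y)$ with bounded gradient. As before $a$ is harmonic and the $\xi$-component of $dy$ vanishes. Being affine on the universal cover, periodic in $t$ and of mean value zero at $s=0$, the function $a$ is a multiple of $s$. By monotonicity $\A_n(v_n,h_n)\to c$, so $a=cs/2\pi$. Now (\ref{cr}) shows that $\partial_sy=0$ and that $\partial_ty$ is $c/2\pi$ times the Reeb vector field. \hfill $\square$
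\\ \\
In the situation of the lemma we say that the subsequence has \emph{limit} $x$. A priori $x$ could be multiply covered. The next lemma rules this out, and here the time reversal is essential.

\begin{lemma}\label{simple}
\begin{description}
\item[(i)] If a stationary sequence at level $c$ has limit $x$, then $x$ is an embedding of $\R/c\Z$, and its image is the preimage of a simple orbit of $\lambda$ of period $c$.
\item[(ii)] Suppose that $k$ stationary sequences, indexed by the same integers $n$ but possibly at different levels, have limits with pairwise distinct images. Then any two of these images have linking number one, and the link formed by them is smoothly concordant to a union of $k$ Hopf fibers.
\end{description}
\end{lemma}
\textbf{Proof: }In this proof all linking numbers are taken in $S^3$.

\emph{Step 1: Discs.} Consider a stationary sequence $v_n$ with limit $x$, and let $K$ be the image of $x$, oriented by the flow. For large $n$ we have $\partial_sa_n>0$ on $[-1,1]\times S^1$, and in this region the set $\{a_n=h_n\}$ is a graph $s=s_n(t)$ with $s_n\to0$ in $C^\infty$. The function $a_n$ is subharmonic and tends to $-\infty$ as $s\to-\infty$. By the maximum principle $a_n<h_n$ for $s<s_n(t)$. Therefore
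$$D_n=\{0\}\cup u_n\big(\{s\leq s_n(t)\}\big)$$
is a properly embedded holomorphic disc in the ball $B_n=\{|z|\leq e^{\tau(h_n)}\}\subset\C^2$, transverse to $\partial B_n=\{h_n\}\times S^3$. Its boundary is the knot $K_n(t)=y_n(s_n(t),t)$, which converges in $C^\infty$ to the loop $x(ct/2\pi)$.

\emph{Step 2: Linking.} Let $v_n'$ be a second stationary sequence, with limit $x'$, such that $K'\neq K$. For large $n$ the lines $w_{v_n}$ and $w_{v_n'}$ are distinct, since otherwise the cylinders would differ only by a rotation, see (\ref{symmetry}). The discs $D_n$ and $D_n'$ lie in the same ball, and by Theorem~\ref{gromov} they meet only at the origin, transversally and positively. Hence $K_n$ and $K_n'$ have linking number one. If $x$ and $x'$ cover their images $\mu$ and $\mu'$ times, we obtain in the limit
$$\mu\mu'\,\lk(K,K')=1.$$
Consequently $\mu=\mu'=1$ and $\lk(K,K')=1$.

\emph{Step 3: Time reversal.} By (\ref{symmetry}) we have $K=-K$, so $K$ is the full preimage of an orbit $\gamma$ of $\lambda$. The sequence $jv_n$ is stationary as well and has the limit $t\mapsto jx(-t)$. Its image is the preimage of $\bar\gamma$, which differs from $K$ by (\ref{free}). By Step 2 the map $x$ is an embedding and $\lk(\gamma,\bar\gamma)=1$. Since $K$ covers $\gamma$ twice and $\Pi^*\lambda=2\alpha$, the period of $\gamma$ is $\int_K\alpha=c$.

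\emph{Step 4: Self-linking.} This is the usual adjunction argument. Let $Z$ be the lift to $S^3$ of a nowhere vanishing section of $\xi$ over $\Sigma$. Since $x$ is embedded, $\slk(\gamma)$ equals for large $n$ the linking number of $K_n$ with its push-off along $Z$. Along $K_n$ the complex lines $TD_n$ and $\xi$ are transverse, because $da$ vanishes on $\xi$ but not on $TD_n$. Thus $Z$ trivializes the normal bundle $\nu$ of $D_n$ along the boundary. Pushing $D_n$ off itself along an extension of $Z$, we see that $\slk(\gamma)$ is the relative Chern number $c_1(\nu,Z)$.

The section $\partial_a\wedge Z$ of the complex determinant bundle of $(TB_n,J_n)$ over $\partial B_n$ extends to $B_n$ without zeros, since every map $S^3\to\C^*$ is nullhomotopic. By (\ref{cr}) we have along $K_n$
$$\partial_su_n\wedge Z=(\partial_sa_n-i\partial_ta_n)\,\partial_a\wedge Z,$$
and the factor has positive real part. Over $D_n$ the determinant bundle is $TD_n\otimes\nu$, so that
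$$0=c_1(TD_n,\partial_su_n)+c_1(\nu,Z).$$
The vector $\partial_su_n$ points out of the disc, so the first summand is one. Hence $\slk(\gamma)=-1$, which completes the proof of (i).

\emph{Step 5: Concordance.} In the situation of (ii) the linking numbers were computed in Step 2. Fix $n$ so large that the boundaries of the $k$ discs form a link isotopic to the limit link. Near the origin the discs are smooth complex curves with distinct tangent lines. They therefore meet a small sphere about the origin in a link isotopic to $k$ Hopf fibers. Outside this sphere they are disjoint embedded annuli, which form the desired concordance. \hfill $\square$

\section{The main result and proof}

\begin{thm}\label{main}
Let $\lambda=f\lambda_0$ be a real contact form on $\Sigma=S^*S^2$. Then there exist numbers
$$2\pi\min f\leq c_1\leq c_2\leq c_3\leq2\pi\max f$$
and nonempty compact $\rho$-invariant sets $\Gamma_1,\Gamma_2,\Gamma_3\subset\Sigma$ with the following properties.
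\begin{description}
\item[(i)] The set $\Gamma_i$ is a union of simple orbits of period $c_i$.
\item[(ii)] Any two distinct orbits in $\Gamma_1\cup\Gamma_2\cup\Gamma_3$ have linking number one. The preimage in $S^3$ of any $k$ of them is smoothly concordant to a union of $k$ Hopf fibers.
\item[(iii)] If $c_1=c_2$ or $c_2=c_3$, then $\Gamma_2$ meets every path in $\Sigma$ which joins a point to its image under $\rho$, and it consists of infinitely many orbits.
\item[(iv)] If $c_1=c_3$, then $\Gamma_2=\Sigma$.
\end{description}
In particular, $\lambda$ has three distinct pairs $\{\gamma_i,\bar\gamma_i\}$ of simple orbits such that any two of these six orbits have linking number one.
\end{thm}

\begin{cor}\label{geodesics}
Every Riemannian or reversible Finsler metric on $S^2$ has three simple closed geodesics any two of which meet in exactly two points.
\end{cor}

\begin{cor}\label{zoll}
For a real contact form on $\Sigma$ the following are equivalent.
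\begin{description}
\item[(i)] All simple orbits have the same period.
\item[(ii)] All Reeb trajectories are closed.
\item[(iii)] All Reeb trajectories are simple orbits of the same period.
\end{description}
\end{cor}

The remaining tool is the Krasnoselskii genus, which is recalled in the appendix. The quotient of $S^3$ by the Hopf flow is a two-sphere on which $j$ acts as the antipodal map. If $X\subset S^3$ is closed and invariant under the Hopf flow and under $j$, we write $\gen(X)$ for the genus of its image in this two-sphere.
\\ \\
\textbf{Proof of Theorem~\ref{main}: }For $i=1,2,3$ define
$$c_{n,i}(h)=\inf\big\{c\in\R:\gen\{v\in S^3:\A_n(v,h)\leq c\}\geq i\big\}.$$
By Lemmas~\ref{action} and \ref{genus} these numbers lie in $[2\pi m,2\pi M]$ and are nondecreasing in $i$ and in $h$. Divide $[-n^2,n^2]$ into $n$ intervals of length $2n$. On at least one of them the function $c_{n,1}+c_{n,2}+c_{n,3}$, and hence each summand, increases by at most $6\pi M/n$. Let $h_n$ be its midpoint. After passing to a subsequence we have $c_{n,i}(h_n)\to c_i$, and there are numbers $\epsilon_n\to0$ such that
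\begin{equation}\label{plateau}
|c_{n,i}(h_n\pm n)-c_i|<\epsilon_n,\qquad i=1,2,3.
\end{equation}
Consider the closed invariant sets
$$X_{n,i}=\big\{v\in S^3:\ c_i-\epsilon_n\leq\A_n(v,h_n-n),\quad\A_n(v,h_n+n)\leq c_i+\epsilon_n\big\}.$$
Since $\A_n$ is monotone in $h$, every sequence $v_n\in X_{n,i}$ is stationary at level $c_i$. We claim that
\begin{equation}\label{multiplicity}
\gen(X_{n,i})\geq\#\{l:c_l=c_i\}.
\end{equation}
Indeed, let $l_-$ and $l_+$ be the smallest and the largest index $l$ with $c_l=c_i$. By (\ref{plateau}) the set $U=\{\A_n(\cdot,h_n+n)\leq c_i+\epsilon_n\}$ has genus at least $l_+$, while $V=\{\A_n(\cdot,h_n-n)\leq c_i-\epsilon_n\}$ has genus at most $l_--1$. Because $U\subset X_{n,i}\cup V$, the claim follows from Lemma~\ref{genus}.

Let $Y_{n,i}\subset S^3$ be the image of $X_{n,i}$ under $v\mapsto y^n_{v,h_n}(0,0)$. This set is compact and by (\ref{multiplicity}) not empty. By (\ref{symmetry}) it is $j$-invariant and contains the whole loop $y^n_{v,h_n}(0,\cdot)$ for each $v\in X_{n,i}$. After passing to a further subsequence, $Y_{n,i}$ converges for $i=1,2,3$ in the Hausdorff metric to a nonempty compact $j$-invariant set $Y_i$. We define
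$$\Gamma_i=\Pi(Y_i).$$

Every point of $Y_i$ is the limit of points $y^n_{v_n,h_n}(0,0)$ with $v_n\in X_{n,i}$, where $n$ runs through the \emph{entire} subsequence just chosen. By Lemma~\ref{compact} a subsequence of $v_n$ has a limit, which passes through the given point and is contained in $Y_i$. Hence (i) follows from Lemma~\ref{simple}\,(i). Given finitely many distinct orbits in $\Gamma_1\cup\Gamma_2\cup\Gamma_3$, we choose such a sequence for a point above each of them and extract a common subsequence along which all of them have limits. Then (ii) follows from Lemma~\ref{simple}\,(ii).

To prove (iii), suppose that a path $\eta$ joins a point to its image under $\rho$ and avoids $\Gamma_2$. Then $\Lambda=\eta+\rho_*\eta$ is a cycle which avoids $\Gamma_2$ and satisfies $\rho_*\Lambda=\Lambda$. A lift of $\eta$ joins some $y\in S^3$ to $\pm jy$, so a lift of $\Lambda$ joins $y$ to $(\pm j)^2y=-y$. Hence $\Lambda$ is noncontractible. Fix $n$ so large that $\Pi(Y_{n,2})$ is disjoint from $\Lambda$. By (\ref{symmetry}), for $v\in X_{n,2}$ the path
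$$\ell_v(t)=\Pi\big(y^n_{v,h_n}(0,t)\big),\qquad t\in[0,\pi],$$
is a noncontractible loop disjoint from $\Lambda$, and $\ell_{jv}$ is the loop $\rho\circ\ell_v$ traversed backwards. The function $v\mapsto\lk(\ell_v,\Lambda)$ on $X_{n,2}$ is continuous and invariant under the Hopf flow. It has no zeros by property (c) of the linking number, and changes sign under $j$ by property (b). Therefore $\gen(X_{n,2})\leq1$. If $c_1=c_2$ or $c_2=c_3$, this contradicts (\ref{multiplicity}). So in this case $\Gamma_2$ meets every such path. Since the complement of finitely many orbits is nonempty and connected, $\Gamma_2$ contains infinitely many orbits.

If $c_1=c_3$, then $\gen(X_{n,2})=3$ by (\ref{multiplicity}), and so $X_{n,2}=S^3$ by Lemma~\ref{genus}. By Lemma~\ref{action}\,(iii) we get $Y_{n,2}=S^3$, which proves (iv).

For the last assertion choose one orbit from each $\Gamma_i$ if $c_1<c_2<c_3$, and use (iii) otherwise. This completes the proof of the theorem. \hfill $\square$
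\\ \\
\textbf{Proof of Corollary~\ref{geodesics}: }By Lemma~\ref{finsler}\,(iii) the three pairs of orbits project to three distinct simple closed geodesics. By Lemma~\ref{finsler}\,(i) any two of them have $1+1$ points in common. \hfill $\square$
\\ \\
\textbf{Proof of Corollary~\ref{zoll}: }Clearly (iii) implies (i) and (ii). If (i) holds, then $c_1=c_3$, and (iii) follows from Theorem~\ref{main}\,(iv).

Assume (ii). The main theorem of \cite{fls} states that if all leaves of a real Hamiltonian structure on $\R P^3$ with fixed point free involution are closed, then they are the orbits of a smooth free circle action. Hence any two orbits of $\lambda$ are joined by a smooth isotopy $\gamma_r$ of orbits. The period is constant along it by Stokes' theorem. The numbers $\slk(\gamma_r)$ and $\lk(\gamma_r,\bar\gamma_r)$ are constant as well, the second one because of (\ref{free}). By Theorem~\ref{main} some orbit is simple, and therefore all are. \hfill $\square$
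\\ \\
Applied to half of a fiber of $\Sigma\to S^2$, part (iii) of the theorem also shows that if the simple orbits have at most two different periods, then the simple orbits of period $c_2$ project onto all of $S^2$. For geodesic flows this is proved in \cite{mazzucchelli-suhr, dmms}.

\appendix

\section{The genus}

Let $X\subset S^2$ be closed and invariant under the antipodal map. Its \emph{Krasnoselskii genus} $\gen(X)$ is the smallest integer $k\geq0$ for which there is a continuous odd map $X\to\R^k\setminus\{0\}$. Only the empty set has genus zero. We have used the following standard properties.

\begin{lemma}\label{genus}
Let $X,X'\subset S^2$ be closed and invariant under the antipodal map.
\begin{description}
\item[(i)] If $X\subset X'$, then $\gen(X)\leq\gen(X')$.
\item[(ii)] $\gen(X\cup X')\leq\gen(X)+\gen(X')$.
\item[(iii)] $\gen(S^2)=3$, and $\gen(X)\leq2$ if $X\neq S^2$.
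\end{description}
\end{lemma}
\textbf{Proof: }Assertion (i) follows by restriction. For (ii) extend odd maps $X\to\R^k\setminus\{0\}$ and $X'\to\R^{k'}\setminus\{0\}$ to continuous maps from $S^2$ to $\R^k$ and $\R^{k'}$ by Tietze's theorem, and take their odd parts. Together they give an odd map to $\R^{k+k'}$ without zeros on $X\cup X'$. The equality in (iii) is the theorem of Borsuk and Ulam. If $X$ misses a pair of antipodal points, then the orthogonal projection along the axis through these points is an odd map $X\to\R^2\setminus\{0\}$. \hfill $\square$

\end{document}
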